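\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\usepackage{mathrsfs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\operatorname{Id}}

\begin{document}

\title[An explicit solution of the Bourgain--Brezis problem]{An explicit solution of the Bourgain--Brezis problem for Hodge systems}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
	Let $1\leq l\leq n-1$, and let $v$ be an $l$-form on $\R^n$ with coefficients in $\dot F^{n/p}_{p,q}$ or $\dot B^{n/p}_{p,q}$, where $1<p,q<\infty$. We give a formula for a bounded continuous form $u$ in the same space such that $du=dv$. Each Littlewood--Paley block of $v$ is corrected by one exact form, and the corrected blocks are dominated pointwise by the terms of a telescoping series. This gives a short proof of the recent theorems of Ars\'enio and of Dai, Deng, Shi, Wu and Yang, as well as of the original theorem of Bourgain and Brezis, with no relation imposed between $p$, $q$, $l$ and $n$. The proof uses neither duality nor iteration, and its only non-elementary ingredient is the Fefferman--Stein maximal inequality.
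\end{abstract}

\maketitle

\tableofcontents


\section{Introduction and main results}\label{sec:intro}

Let $n\geq2$. Although $\dot W^{1,n}(\R^n)$ contains unbounded functions, Bourgain and Brezis discovered \cite{BB03} that the equation
\begin{equation*}
	\operatorname{div}u=f\in L^n(\R^n)
\end{equation*}
always has a solution in $\dot W^{1,n}\cap L^\infty$. They later proved the analogous result for the exterior derivative on $l$-forms, $1\leq l\leq n-1$, and asked whether it persists in the other critical Sobolev spaces $\dot W^{n/p,p}$ \cite{BB07}. We refer to \cite{VS14} for a survey.

For a function space $Y$, let $Y\Lambda^l$ be the space of $l$-forms with coefficients in $Y$, and give $d[Y\Lambda^l]$ the induced norm $\|dv\|=\inf_{du=dv}\|u\|_{Y\Lambda^l}$. The question is then whether
\begin{equation}\label{eq:BB}
	d\big[Y\Lambda^l\big]=d\big[(Y\cap L^\infty)\Lambda^l\big],
	\qquad\text{with equivalent induced norms}.
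\end{equation}
It makes sense for all critical Triebel--Lizorkin and Besov spaces, whose definitions are recalled in Section~\ref{sec:prelim}. The results closest to ours are gathered in the next statement, where $p'$ is the exponent conjugate to $p$. None of them is used below.

\begin{thm}[\cite{BRWY19,Ars26a,Ars26b,DDSWY26}]\label{thm:known}
	Let $n\geq2$, $1\leq l\leq n-1$ and $1<p<\infty$. Then \eqref{eq:BB} holds in the following cases.
	\begin{enumerate}[label=(\roman*),font=\upshape]
		\item\label{k1} $Y=\dot F^{n/p}_{p,q}$, with $1<q<\infty$ and $n<p+l$.
		\item\label{k2} $Y=\dot F^{n/p}_{p,q}$, with $p\leq q\leq2$, $q'$ even and $p'/q'\in\mathbb N$; or $Y=\dot B^{n/p}_{p,q}$, with $1\leq q\leq p\leq2$ and $p'$ even. This includes $Y=\dot H^{n/2}$.
		\item\label{k3} The two ranges in \ref{k2}, without the arithmetic conditions.
		\item\label{k4} $Y=\dot W^{n/p,p}$.
	\end{enumerate}
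\end{thm}

Two methods lie behind these results. Case \ref{k1}, due to Bousquet, Russ, Wang and Yung \cite{BRWY19} after earlier work of Bousquet, Mironescu and Russ \cite{BMR13}, comes from the nonlinear approximation lemma of Bourgain and Brezis, followed by an iteration. The other cases are obtained from the Hahn--Banach theorem and a dual inequality for integrable forms, a route already taken for $p=2$ in \cite{BB03,Maz10}. In \ref{k2}, Ars\'enio \cite{Ars26a} proves the dual inequality by expanding integer powers and estimating multilinear kernels attached to the trace-free Beurling--Ahlfors transform. In \ref{k3}, he replaces the expansion by a nonlinear cancellation estimate \cite{Ars26b}, based on Stolyarov's work on Maz'ya's $\Phi$-inequalities \cite{Sto24}. Case \ref{k4} was obtained by Dai, Deng, Shi, Wu and Yang \cite{DDSWY26} from a version of Stolyarov's theorem for operator-valued kernels. For an approach by interpolation, see \cite{Cur26}.

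\medskip

Our aim is to show that both methods can be bypassed, because a bounded primitive can be written down directly. The same argument treats all exponents.

\begin{thm}[Bourgain--Brezis estimates]\label{thm:main}
	Let $n\geq2$, $1\leq l\leq n-1$ and $1<p<\infty$. Let
	\begin{equation*}
		Y=\dot F^{\frac np}_{p,q}(\R^n),\quad 1<q<\infty,
		\qquad\text{or}\qquad
		Y=\dot B^{\frac np}_{p,q}(\R^n),\quad 1\leq q<\infty.
	\end{equation*}
	For every $v\in Y\Lambda^l$, there is a continuous form $u\in(Y\cap L^\infty)\Lambda^l$ such that $du=dv$ and
	\begin{equation*}
		\|u\|_{Y\Lambda^l}+\|u\|_{L^\infty\Lambda^l}\lesssim\|v\|_{Y\Lambda^l}.
	\end{equation*}
	In particular, \eqref{eq:BB} holds.
\end{thm}

This contains all of Theorem~\ref{thm:known}. Some cases, such as $\dot F^{n/p}_{p,q}$ with $p\leq n-l$ and $q>2$, appear to be new.

Here is the formula. Take $r=\max\{p,q\}$, and let $v_j=\Delta_jv$ be the dyadic blocks of $v\neq0$. Define a finite measure and a sequence of vector fields by
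\begin{equation}\label{eq:nu}
	d\nu(y)=\sum_{j\in\Z}2^{jn}|v_j(y)|^r\,dy
\end{equation}
and
\begin{equation}\label{eq:h}
	h_j=-4^{-j}\nabla\log W_j,
	\qquad
	W_j(x)=\int_{\R^n}\frac{d\nu(y)}{\sqrt{1+4^j|x-y|^2}}.
\end{equation}
With $\iota_h$ denoting contraction with a vector field $h$, the solution is
\begin{equation}\label{eq:u}
	u=\sum_{j\in\Z}u_j,
	\qquad
	u_j=v_j-\frac1l\,d\big(\iota_{h_j}v_j\big).
\end{equation}

The formula is motivated by a single logarithmic singularity. The form $\log\log(1/|x|)\,dx_1$ is unbounded near the origin, but subtracting $d\big(x_1\log\log(1/|x|)\big)$ makes it bounded there. More generally, if $h(x)=x-c$, then $\omega-\frac1l d(\iota_h\omega)$ vanishes at $c$ for every smooth $l$-form $\omega$. One would like to apply this correction at each scale, with $c$ placed where $v$ concentrates. The fields $h_j$ make this choice automatically. For instance, if $\nu$ were a Dirac mass at $c$, we would have $h_j(x)=(x-c)/(1+4^j|x-c|^2)$. For a general measure, the error is controlled by the decrease, from one scale to the next, of
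\begin{equation}\label{eq:V}
	V_j(x)=\int_{\R^n}\frac{d\nu(y)}{1+2^j|x-y|}.
\end{equation}
Indeed, we shall prove the pointwise inequality
\begin{equation}\label{eq:key}
	|u_j(x)|\lesssim V_j(x)^{\frac1r}-V_{j+1}(x)^{\frac1r},
\end{equation}
and boundedness follows by summing over $j$.

\medskip

Several ingredients have antecedents. Modifying each dyadic block with the help of smooth majorants is the strategy of \cite{BB03,BB07,BMR13,BRWY19}, although there the modification is not exact and leaves an error to be iterated away. The correction $d\iota_{x-c}$ comes from the homotopy formula in the Poincar\'e lemma, and test functions containing a polynomial factor are used to similar effect in \cite{BVS14}. The idea of telescoping a monotone quantity whose increments measure the distance to a Dirac mass is taken from Stolyarov \cite{Sto22,Sto24} and from the martingale model of \cite{ASW21}. In those works it is applied to integrable data, after integration in space. Here it is applied at each point, to the measure \eqref{eq:nu}. Finally, the estimate of $u$ in $Y$ is the classical argument for symbols of type $(1,1)$, as in \cite{Mey81}. What we believe to be new is the formula \eqref{eq:nu}--\eqref{eq:u} together with the inequality \eqref{eq:key}.

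\medskip

Section~\ref{sec:prelim} fixes notation and recalls standard inequalities. The fields $h_j$ are estimated in Section~\ref{sec:fields}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:selection}. The remaining parts are not needed for that proof. Section~\ref{sec:consequences} records the resulting Hodge decomposition, and Appendix~\ref{app:kernel} recovers the endpoint cancellation theorem of \cite{Ars26a} by computing a kernel.


\section{Preliminaries}\label{sec:prelim}

The implied constant in $A\lesssim B$ may depend on the dimension, the exponents, the number of derivatives involved and the choice of dyadic decomposition. It never depends on $v$, $\nu$, the point $x$ or the dyadic indices.

\subsection{Homogeneous function spaces}

As in \cite{Tri83,Ars26a}, we work in the space $\mathscr S_0'$ of tempered distributions modulo polynomials. Choose a nonnegative radial $\varphi\in C_c^\infty(\R^n\setminus\{0\})$ with $\sum_{j\in\Z}\varphi(2^{-j}\xi)=1$ for $\xi\neq0$, and write
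\begin{equation*}
	\Delta_j=\varphi(2^{-j}D),\qquad v_j=\Delta_jv.
\end{equation*}
Then $v=\sum_jv_j$ in $\mathscr S_0'$. The spaces $\dot F^s_{p,q}$ and $\dot B^s_{p,q}$ consist of those $v\in\mathscr S_0'$ for which
\begin{equation*}
	\|v\|_{\dot F^s_{p,q}}=\big\|2^{js}v_j\big\|_{L^p\ell^q}
	\qquad\text{and}\qquad
	\|v\|_{\dot B^s_{p,q}}=\big\|2^{js}v_j\big\|_{\ell^qL^p},
\end{equation*}
respectively, are finite. Recall that $\dot W^{s,p}=\dot F^s_{p,2}$ for $1<p<\infty$, and $\dot H^s=\dot F^s_{2,2}$. For forms we use the same definitions, with the Euclidean norm on $\Lambda^l$, and we usually drop $\Lambda^l$ from the notation for norms.

Let $M$ be the Hardy--Littlewood maximal operator. It is bounded on $L^p$ for $1<p<\infty$, and the Fefferman--Stein inequality \cite{FS71} states that
\begin{equation}\label{eq:FS}
	\|Mf_j\|_{L^p\ell^q}\lesssim\|f_j\|_{L^p\ell^q},
	\qquad 1<p,q<\infty.
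\end{equation}
For a fixed Schwartz function $\psi$, set $\psi_j(x)=2^{jn}\psi(2^jx)$. Then $|\psi_j*f|\lesssim Mf$; see \cite[Chapter~III, \S2]{Ste70}.

If we choose $\psi$ with $\widehat\psi=1$ on the support of $\varphi$, then $2^{-j|\alpha|}\partial^\alpha v_j=(\partial^\alpha\psi)_j*v_j$ for every multi-index $\alpha$. The maximal bound above and H\"older's inequality give, respectively,
\begin{align}
	2^{-j|\alpha|}|\partial^\alpha v_j(x)|&\lesssim Mv_j(x),\label{eq:max}
	\\
	2^{-j|\alpha|}|\partial^\alpha v_j(x)|&\lesssim
	\bigg(\int_{\R^n}\frac{2^{jn}|v_j(y)|^r}{1+2^j|x-y|}\,dy\bigg)^{\frac1r},
	\qquad 1\leq r<\infty.\label{eq:holder}
\end{align}
Young's inequality gives $2^{jn/r}\|v_j\|_{L^r}\lesssim2^{jn/p}\|v_j\|_{L^p}$ for $r\geq p$. Hence, for $Y$ as in Theorem~\ref{thm:main} and $r=\max\{p,q\}$,
\begin{equation}\label{eq:embedding}
	\|v\|_{\dot B^{n/r}_{r,r}}
	\lesssim\big\|2^{jn/p}v_j\big\|_{\ell^rL^p}
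	\leq\|v\|_Y.
\end{equation}
The last step uses $\ell^q\subset\ell^r$ and, in the Triebel--Lizorkin case, Minkowski's inequality $\|\cdot\|_{\ell^rL^p}\leq\|\cdot\|_{L^p\ell^r}$.

\subsection{Differential forms}

Let $\iota_i$ be contraction with the $i$th coordinate vector, so that $\iota_h=\sum_ih^i\iota_i$ for a vector field $h=(h^1,\ldots,h^n)$. The operator $dx_i\wedge\iota_i$ fixes a basis form $dx_I$ if $i\in I$ and kills it otherwise. Thus every $l$-form satisfies
\begin{equation}\label{eq:euler}
	\sum_{i=1}^ndx_i\wedge\iota_i\omega=l\omega.
\end{equation}
For smooth $h$ and $\omega$, and $l\geq1$, the Leibniz rule then gives
\begin{equation*}
	\omega-\frac1l\,d(\iota_h\omega)
	=\frac1l\sum_{i=1}^n\Big((dx_i-dh^i)\wedge\iota_i\omega-h^i\,d(\iota_i\omega)\Big).
\end{equation*}
Consequently,
\begin{equation}\label{eq:correction}
	\Big|\omega-\frac1l\,d(\iota_h\omega)\Big|
	\lesssim|\nabla h-\Id|\,|\omega|+|h|\,|\nabla\omega|.
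\end{equation}
This is the only property of $d$ that we need besides $d^2=0$.


\section{Vector fields adapted to a measure}\label{sec:fields}

In view of \eqref{eq:correction}, we want $h_j$ to be small and $\nabla h_j$ to be close to the identity. The following lemma bounds both errors by the relative decrease of $V_j$. Note that, directly from \eqref{eq:V},
\begin{equation}\label{eq:monotone}
	0<V_{j+1}\leq V_j\leq\nu(\R^n).
\end{equation}

\begin{lem}\label{lem:fields}
	Let $\nu$ be any nonzero finite positive measure on $\R^n$, and define $h_j$ and $V_j$ by \eqref{eq:h} and \eqref{eq:V}. Then $h_j$ is smooth,
	\begin{equation}\label{eq:smooth}
		|\partial^\alpha h_j|\lesssim2^{j(|\alpha|-1)}
	\end{equation}
	for every multi-index $\alpha$, and
	\begin{equation}\label{eq:defect}
		2^j|h_j|+|\nabla h_j-\Id|\lesssim1-\frac{V_{j+1}}{V_j}.
	\end{equation}
\end{lem}

\begin{proof}
	Replacing $\nu$ by its image under $y\mapsto2^jy$, we may assume that $j=0$. Write $h=h_0$ and $W=W_0=w*\nu$, where $w(z)=(1+|z|^2)^{-1/2}$.

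	Since $|\partial^\beta w|\lesssim w$ and $\nu$ is positive, the function $W$ is smooth and each ratio $\partial^\beta W/W$ is bounded independently of $\nu$. The components of $h=-\nabla W/W$ and their derivatives are polynomials in these ratios. This proves \eqref{eq:smooth}.

	Next, we have
	\begin{equation*}
		\nabla w=-w^3z,
		\qquad
		\nabla^2w+w\Id=w^3|z|^2\Id+3w^5z\otimes z.
	\end{equation*}
	Since $w\leq1$ and $|z|w\leq1$, it follows that
	\begin{equation*}
		|\nabla w|+|\nabla^2w+w\Id|
		\lesssim\frac{|z|}{1+|z|^2}
		\lesssim\frac{|z|}{(1+|z|)(1+2|z|)}
		=\frac1{1+|z|}-\frac1{1+2|z|}.
	\end{equation*}
	We convolve this inequality with $\nu$ and divide by $W$. As $W\geq V_0$, we get
	\begin{equation*}
		|h|+\frac{|\nabla^2W+W\Id|}{W}\lesssim\frac{V_0-V_1}{V_0}.
	\end{equation*}
	This implies \eqref{eq:defect}, because $|h|\lesssim1$ and
	\begin{equation*}
		\nabla h-\Id=h\otimes h-\frac{\nabla^2W+W\Id}{W}.\qedhere
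	\end{equation*}
\end{proof}


\section{The bounded selection}\label{sec:selection}

Throughout this section, $1\leq l\leq n-1$, $1\leq r<\infty$, and $v$ is a nonzero element of $\dot B^{n/r}_{r,r}\Lambda^l$. The measure $\nu$ in \eqref{eq:nu} is then nonzero and finite, with
\begin{equation}\label{eq:mass}
	\nu(\R^n)^{\frac1r}=\|v\|_{\dot B^{n/r}_{r,r}}.
\end{equation}
We define $u_j$ by \eqref{eq:u}. We first show that their sum is bounded, and then that it is as regular as $v$.

\subsection{The uniform estimate}

\begin{prop}[Telescoping bound]\label{prop:bounded}
	The series $u=\sum_ju_j$ converges absolutely and locally uniformly. Its sum is continuous and satisfies $du=dv$. Moreover, for every $x\in\R^n$,
	\begin{equation}\label{eq:bounded}
		\sum_{j\in\Z}|u_j(x)|\lesssim\|v\|_{\dot B^{n/r}_{r,r}}.
	\end{equation}
\end{prop}

\begin{proof}
	Since $2^{jn}|v_j(y)|^r\,dy\leq d\nu(y)$, inequality \eqref{eq:holder} gives
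	\begin{equation*}
		|v_j|+2^{-j}|\nabla v_j|\lesssim V_j^{\frac1r}.
	\end{equation*}
	Combining this with \eqref{eq:correction} and \eqref{eq:defect}, we find
	\begin{equation*}
		|u_j|
		\lesssim|\nabla h_j-\Id|\,|v_j|+|h_j|\,|\nabla v_j|
		\lesssim\Big(1-\frac{V_{j+1}}{V_j}\Big)V_j^{\frac1r}
		\leq r\Big(V_j^{\frac1r}-V_{j+1}^{\frac1r}\Big),
	\end{equation*}
	where the last step is Bernoulli's inequality $1-t\leq r(1-t^{1/r})$, for $0\leq t\leq1$. This is \eqref{eq:key}. Summing over $j$ and using \eqref{eq:monotone} and \eqref{eq:mass}, we obtain \eqref{eq:bounded}.

	The terms $V_j^{1/r}-V_{j+1}^{1/r}$ are continuous and nonnegative. Their sum is identically $\nu(\R^n)^{1/r}$, since $V_j(x)$ tends to $\nu(\R^n)$ as $j\to-\infty$ and to $\nu(\{x\})=0$ as $j\to+\infty$. By Dini's theorem, their series converges locally uniformly. Hence so does $\sum_ju_j$, and $u$ is continuous.

	Finally, \eqref{eq:bounded} and dominated convergence show that $\sum_ju_j$ converges to $u$ as a tempered distribution. As $du_j=dv_j$, we conclude that $du=\sum_jdv_j=dv$ in $\mathscr S_0'$.
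\end{proof}

\subsection{Triebel--Lizorkin and Besov estimates}

The next estimate uses only the bounds \eqref{eq:smooth} on $h_j$, and is not restricted to critical spaces.

\begin{prop}[Preservation of regularity]\label{prop:regularity}
	Let $s>0$ and $1<p<\infty$. Let $Z=\dot F^s_{p,q}$ with $1<q<\infty$, or $Z=\dot B^s_{p,q}$ with $1\leq q<\infty$. If $v$ also belongs to $Z\Lambda^l$, then so does $u$, and $\|u\|_Z\lesssim\|v\|_Z$.
\end{prop}

\begin{proof}
	By \eqref{eq:max}, \eqref{eq:smooth} and the Leibniz rule,
	\begin{equation*}
		|\partial^\alpha u_j|\lesssim2^{j|\alpha|}Mv_j.
	\end{equation*}
	In particular, $|\Delta_ku_j|\lesssim M^2v_j$, where $M^2=M\circ M$. Now fix an integer $N\geq s$ and set $\widetilde\varphi(\xi)=|\xi|^{-2N}\varphi(\xi)$. Since $|D|^{2N}$ is a differential operator of order $2N$, we also have
	\begin{equation*}
		|\Delta_ku_j|
		=2^{-2Nk}\big|\widetilde\varphi(2^{-k}D)|D|^{2N}u_j\big|
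		\lesssim2^{-2N(k-j)}M^2v_j.
	\end{equation*}
	By \eqref{eq:bounded} and dominated convergence, $\Delta_ku=\sum_j\Delta_ku_j$. Using the first bound for $j\geq k$ and the second for $j<k$, we arrive at
	\begin{equation*}
		2^{ks}|\Delta_ku|\lesssim\sum_{j\in\Z}2^{-s|k-j|}M^2\big(2^{js}v_j\big).
	\end{equation*}
	The right-hand side is a convolution with a summable sequence. In the Triebel--Lizorkin case, we take the $\ell^q$ norm in $k$, then the $L^p$ norm, and apply \eqref{eq:FS} twice. In the Besov case, we take the $L^p$ norm first, use the boundedness of $M$ on $L^p$, and then take the $\ell^q$ norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	If $v=0$, take $u=0$. Otherwise, let $r=\max\{p,q\}$. By \eqref{eq:embedding}, we have $\|v\|_{\dot B^{n/r}_{r,r}}\lesssim\|v\|_Y$. Proposition~\ref{prop:bounded} therefore provides a continuous form $u$ with $du=dv$ and $\|u\|_{L^\infty}\lesssim\|v\|_Y$. Proposition~\ref{prop:regularity}, with $Z=Y$, gives $\|u\|_Y\lesssim\|v\|_Y$.

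	Taking the infimum over all primitives of $dv$ in $Y\Lambda^l$ bounds the norm of $dv$ in $d[(Y\cap L^\infty)\Lambda^l]$ by a multiple of its norm in $d[Y\Lambda^l]$. The reverse inequality is immediate, so \eqref{eq:BB} holds.
\end{proof}

\begin{rem}
	When $q>1$, no bounded selection $v\mapsto u$ can be linear \cite[Section~8]{Ars26a}. In \eqref{eq:u}, the nonlinearity enters only through the measure $\nu$. The construction needs $\nu$ to be finite, and so it says nothing about $\dot B^{n/p}_{p,\infty}$.
\end{rem}


\section{Consequences for Hodge decompositions}\label{sec:consequences}

As in \cite{BB07,Ars26a}, a bounded selection yields a Hodge decomposition with bounded potentials. We denote by $d^*$ the codifferential and by $\star$ the Hodge star operator.

\begin{cor}\label{cor:hodge}
	Let $Y$ be as in Theorem~\ref{thm:main}, and let $Y_{-1}$ be the corresponding space with smoothness $\frac np-1$. If $2\leq l\leq n-2$, every $f\in Y_{-1}\Lambda^l$ can be written as
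	\begin{equation*}
		f=da+d^*b,
		\qquad
		\|a\|_{(Y\cap L^\infty)\Lambda^{l-1}}+\|b\|_{(Y\cap L^\infty)\Lambda^{l+1}}\lesssim\|f\|_{Y_{-1}\Lambda^l}.
	\end{equation*}
	The same is true for $l=n\geq2$, with $b=0$. That is, every scalar $f\in Y_{-1}$ is the divergence of a vector field in $Y\cap L^\infty$.
\end{cor}

\begin{proof}
	Set $a_0=d^*|D|^{-2}f$ and $b_0=d|D|^{-2}f$. These forms have coefficients in $Y$, with norms controlled by $\|f\|_{Y_{-1}}$, and $f=da_0+d^*b_0$. If $l=n$, then $b_0=0$. Apply Theorem~\ref{thm:main} to $a_0$, in degree $l-1$, and, if $l\leq n-2$, to $\star b_0$, in degree $n-l-1$. Since $d^*=\pm\star d\star$, this gives the required potentials.
\end{proof}


\appendix

\section{The kernel of the trace-free Beurling--Ahlfors transform}\label{app:kernel}

The dual method of \cite{Ars26a} starts from an endpoint bound for the operator $S=dd^*|D|^{-2}-\frac ln\Id$ on $l$-forms. We have not needed this bound. For completeness, we derive it from a classical computation with spherical harmonics (compare \cite[Chapter~III, \S3]{Ste70}). By \eqref{eq:euler}, the symbol of $S$ is
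\begin{equation*}
	S(\xi)=\sum_{i,k=1}^n\Big(\frac{\xi_i\xi_k}{|\xi|^2}-\frac{\delta_{ik}}n\Big)dx_i\wedge\iota_k.
\end{equation*}

\begin{prop}[{\cite[Theorem~1.2]{Ars26a}}]
	The operator $|D|^{-n}S$ is bounded from finite $\Lambda^l$-valued measures to $L^\infty\Lambda^l$. It maps integrable forms to bounded continuous forms, and integrable forms of mean zero to continuous forms vanishing at infinity.
\end{prop}

\begin{proof}
	Let $G(x)=|x|^2\log|x|$. For $\lambda>0$, the function $G(\lambda x)-\lambda^2G(x)$ is a polynomial. Away from the origin, $\widehat G$ is therefore radial and homogeneous of degree $-n-2$, so it equals $c|\xi|^{-n-2}$. Here $c\neq0$, since $G$ is not a polynomial. Differentiation gives
	\begin{equation*}
		\Big(\partial_i\partial_k+\frac{\delta_{ik}}n|D|^2\Big)G
		=2\Big(\frac{x_ix_k}{|x|^2}-\frac{\delta_{ik}}n\Big).
	\end{equation*}
	Thus the bounded function $x\mapsto S(x)$ has Fourier transform $-\frac c2|\xi|^{-n}S(\xi)$ away from the origin. It follows that, for every finite measure $\mu$,
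	\begin{equation*}
		|D|^{-n}S\mu=-\frac2c\int_{\R^n}S(\cdot-y)\,d\mu(y)
		\qquad\text{in }\mathscr S_0'.
	\end{equation*}
	The first two assertions follow, since the kernel is bounded and translations are continuous in $L^1$. If $\mu$ has mean zero, we may replace $S(x-y)$ by $S(x-y)-S(x)$. This tends to zero as $|x|\to\infty$ for each $y$, and dominated convergence gives the last assertion.
\end{proof}


\end{document}
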